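\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}
\def\CC{{\mathbb C}}\def\QQ{{\mathbb Q}}\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}\def\ZZ{{\mathbb Z}}
\def\cD{\mathcal D}\def\eps{\varepsilon}
\newcommand{\id}{\operatorname{Id}}

\begin{document}
\title{Pseudo-circle decompositions of the torus\\ over every irrational rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every irrational $\alpha$ we construct a real-analytic, area-preserving, minimal and uniquely ergodic diffeomorphism of the $2$-torus which factors onto the circle rotation of angle $\alpha$, with pseudo-circles as fibres. The factor map is moreover a measure-theoretic isomorphism. Diophantine rotations therefore have non-standard analytic realizations, which answers a question of Fayad and Katok. In class $C^{1.618}$ the whole rotation vector can be prescribed. We also obtain invariant decompositions into pseudo-arcs.
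\end{abstract}

\section{Introduction}

A very regular surface diffeomorphism may preserve very irregular continua (compact connected metric spaces). The standard example is Bing's \emph{pseudo-circle} \cite{Bi}. By a theorem of Fearnley \cite{Fe} it is, up to homeomorphism, the only continuum which:
\begin{itemize}
\item[--] embeds in the sphere as a separating set,
\item[--] is \emph{circle-like}: it maps continuously onto the circle with fibres of arbitrarily small diameter,
\item[--] is \emph{hereditarily indecomposable}: none of its subcontinua is the union of two proper subcontinua.
\end{itemize}
Replacing the circle by an interval defines \emph{arc-like} continua. The \emph{pseudo-arc} is the only non-degenerate continuum which is arc-like and hereditarily indecomposable \cite{Bi}.

Handel \cite{Ha} realized the pseudo-circle as a minimal set of a smooth diffeomorphism. B\'eguin, Crovisier and J\"ager \cite{BCJ} then constructed a minimal real-analytic area-preserving pseudo-rotation of $\TT^2=\RR^2/\ZZ^2$ with an irrational circle factor all of whose fibres are pseudo-circles. The angle of their factor is a very fast limit of rationals and is not prescribed. It has since been shown that a homeomorphism isotopic to the identity with an irrational circle factor is always a pseudo-rotation \cite{KPS}. Liu \cite{Li} has realized every totally irrational rotation vector by a conservative homeomorphism with such a factor, but his examples are not minimal and almost all their fibres are Jordan curves.

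The same restriction on the angle occurs in ergodic theory. A \emph{non-standard realization} of a circle rotation is a volume-preserving diffeomorphism of a compact manifold other than the circle which is measurably isomorphic to it. Anosov and Katok \cite{AK} obtained smooth ones for some Liouville angles, and Fayad, Saprykina and Windsor \cite{FSW} for all Liouville angles. Banerjee \cite{Ba} obtained analytic ones for some Liouville angles. In the smooth skew products of Haupt and J\"ager \cite{HJ} the isomorphism is given by a continuous factor map. Fayad and Katok asked whether a Diophantine rotation can have a non-standard $C^\infty$ realization \cite[Problem 7.9]{FK}; see also \cite{FSW,Be}. To our knowledge this has remained open.

We remove the restriction from both problems with one example. Let $\|t\|$ be the distance from $t$ to $\ZZ$, let $\lambda$ be the area on $\TT^2$, let $\pi_1,\pi_2$ be the coordinate projections, and let $R_a$ be the translation by $a$. A vector $(\alpha,\beta)$ is \emph{totally irrational} if $1,\alpha,\beta$ are linearly independent over $\QQ$. For each irrational $\alpha$, we will see that the set
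$$B_\alpha=\Big\{\beta\in\RR\setminus(\QQ+\QQ\alpha)\ :\ \liminf_{k\to+\infty}\tfrac1k\log\|k\alpha+\beta\|=-\infty\Big\}$$
is a dense $G_\delta$.

\begin{theorem}\label{t.A}
Let $\alpha$ be any irrational number, $\beta\in B_\alpha$ and $\rho=(\alpha,\beta)$. There exist a real-analytic area-preserving diffeomorphism $f$ of $\TT^2$, isotopic to the identity, and a continuous map $p\colon\TT^2\to\TT^1$, homotopic to $\pi_1$, such that:
\begin{itemize}
\item[(i)] $f$ is minimal and uniquely ergodic, and its rotation set is $\{\rho\}$;
\item[(ii)] $p\circ f=R_\alpha\circ p$, and the fibres $p^{-1}(x)$ are pseudo-circles which vary continuously with $x$ in the Hausdorff topology;
\item[(iii)] $p$ is a measure-theoretic isomorphism from $(\TT^2,\lambda,f)$ to $(\TT^1,\mathrm{Leb},R_\alpha)$.
\end{itemize}
Moreover, given a non-decreasing $\mu\colon(0,1]\to(0,\infty)$ with $\mu(t)/t\to\infty$ as $t\to0$, one can require that $p$ has modulus of continuity $t+\mu(t)$.
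\end{theorem}

For instance $\alpha$ may be the golden mean and $p$ may be H\"older of every exponent less than $1$. The last assertion is sharp, since (ii) prevents $p$ from being Lipschitz (Section~\ref{s.remarks}). In finite regularity no arithmetic condition is needed on $\beta$ either. Set $\gamma=(1+\sqrt5)/2$.

\begin{theorem}\label{t.B}
For every totally irrational $\rho=(\alpha,\beta)$ there exist an area-preserving $C^\gamma$ diffeomorphism $f$, isotopic to the identity, and a continuous map $p$, homotopic to $\pi_1$, which satisfy (i) and (ii).
\end{theorem}

The method also gives a dynamical version, on the torus, of the continuous decomposition of the plane into pseudo-arcs due to Lewis and Walsh \cite{LW}.

\begin{theorem}\label{t.C}
For every totally irrational $\rho=(\alpha,\beta)$ there exist an area-preserving $C^\gamma$ diffeomorphism $f$ satisfying (i) and a continuous map $P\colon\TT^2\to\TT^2$, both homotopic to the identity, such that $P\circ f=R_\rho\circ P$ and the fibres of $P$ are pseudo-arcs varying continuously in the Hausdorff topology. For every irrational $\alpha$ and a dense $G_\delta$ set of $\beta$, the map $f$ can be taken real-analytic.
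\end{theorem}

\noindent{\it Idea of the construction.}
We use approximation by conjugation \cite{AK}, in the form where the translation stays fixed (compare \cite{FH}): $f$ is a limit of maps $f_n=H_n^{-1}\circ R_\rho\circ H_n$, with $H_{n+1}=h_{n+1}\circ H_n$. From \cite{BCJ} we take the idea of choosing for $h_{n+1}$ a shear with a crooked profile along an almost vertical linear flow. For Theorem~\ref{t.A} it is given by
$$h_{n+1}^{-1}(x,y)=\Big(x-\tfrac1k\theta(u),\ y+\theta(u)\Big),\qquad u=kx+y .$$
The first new point is that no periodic approximation is used. This shear commutes with $R_\rho$ as soon as $k\alpha+\beta\in\ZZ$, so the whole arithmetic burden can be put on $\beta$.

The second is that the profile $\theta$ can do two things at once. The image of the circle $\{x\}\times\TT^1$ has vertical coordinate $u+\theta(u)-kx$. We make $u+\theta(u)$ crooked, but also close to $0$ modulo $1$ for most $u$. The image curve is then crooked, while most of its mass lies near the single point $(x,-kx)$. Crookedness gives (ii). Concentration of mass in the fibres, which is also the mechanism behind \cite{DG,HJ}, gives (iii).

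\section{A criterion for pseudo-circle fibres and for isomorphism}

We use the maximum norm $|\cdot|$ on $\RR^2$ and $\CC^2$, and the induced distance $d$ on $\TT^2$.

\paragraph{2.a -- Crooked maps.}
Let $Z$ be $\RR$ or $\TT^1$.

\begin{definition*}
A continuous map $g$ from an interval to $Z$ is \emph{$\eps$-crooked} if for all $a\le b$ in the interval there are $a\le s\le t\le b$ such that $g(s)$ is within $\eps$ of $g(b)$ and $g(t)$ is within $\eps$ of $g(a)$. A map $\TT^1\to Z$ is $\eps$-crooked if its composition with $\RR\to\TT^1$ is.
\end{definition*}

A continuous map uniformly within $\eta$ of an $\eps$-crooked map is $(\eps+2\eta)$-crooked. Also, if $g$ is $\eps$-crooked and $\tau$ is a continuous map from an interval to the domain of $g$, then $g\circ\tau$ is $\eps$-crooked. To see this, lift $\tau$ to $\RR$ if necessary. Crookedness of $g$ between $\tau(a)$ and $\tau(b)$ gives two points, and by the intermediate value theorem $\tau$ visits them in the required order.

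The next lemma is a form of Bing's classical argument \cite{Bi}.

\begin{lemma}\label{l.HI}
Let $X$ be a continuum. Assume that for every $\delta>0$ there are $\eps>0$, a continuous map $\xi\colon X\to\TT^1$ and an $\eps$-crooked map $g\colon\TT^1\to Z$ such that any two points of $X$ whose images under $g\circ\xi$ are within $\eps$ are themselves within $\delta$. Then $X$ is hereditarily indecomposable.
\end{lemma}

\begin{proof}
Suppose that a subcontinuum is the union of two proper subcontinua $K$ and $L$. They intersect, and there are points $z\in K\setminus L$ and $z'\in L\setminus K$. Take $\delta$ smaller than the distances from $z$ to $L$ and from $z'$ to $K$. Then $g\xi(z)$ is more than $\eps$ away from $g\xi(L)$, and $g\xi(z')$ is more than $\eps$ away from $g\xi(K)$.

The sets $\xi(K)$ and $\xi(L)$ are intersecting subcontinua of the circle. So there is a path $\tau\colon[0,2]\to\TT^1$ from $\xi(z)$ to $\xi(z')$ with $\tau([0,1])\subset\xi(K)$ and $\tau([1,2])\subset\xi(L)$. As $g\circ\tau$ is $\eps$-crooked, there are $s\le t$ with $g\tau(s)$ within $\eps$ of $g\xi(z')$ and $g\tau(t)$ within $\eps$ of $g\xi(z)$. This forces $s>1$ and $t<1$, a contradiction.
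\end{proof}

\paragraph{2.b -- Objects of the construction.}
Fix a totally irrational vector $\rho=(\alpha,\beta)$ and $r\in[1,\infty]\cup\{\omega\}$; non-integer values of $r$ refer to H\"older classes. Let $\cD^r$ be the group of area-preserving $C^r$ diffeomorphisms of $\RR^2$ which commute with integer translations. For $r=\omega$ we require that the map and its inverse extend holomorphically to $\CC^2$. We use the same letter for such a map and for the map it induces on $\TT^2$, which is isotopic to the identity.

The topology of $\cD^r$ is that of $C^r$ convergence of the maps and of their inverses; for $r=\omega$ this means locally uniform convergence on $\CC^2$. It is given by a complete metric $d_r$. Conjugation by a fixed element of $\cD^\omega$ is continuous on $\cD^r$.

\begin{definition*}
A sequence $w_j=(k_j,l_j)$ of pairs of positive integers is \emph{horizontal} if $l_j/k_j\to0$, and \emph{vertical} if $k_j/l_j\to0$. In both cases $|w_j|\to\infty$. Such a sequence is \emph{$C^r$-resonant} if
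\begin{itemize}
\item[--] $|w_j|^r\,\|w_j\cdot\rho\|\to0$, when $r$ is finite;
\item[--] $|w_j|^M\|w_j\cdot\rho\|\to0$ for every $M$, when $r=\infty$;
\item[--] $e^{M|w_j|}\|w_j\cdot\rho\|\to0$ for every $M$, when $r=\omega$.
\end{itemize}
\end{definition*}

We will build maps $H_n\in\cD^\omega$ and positive numbers $\eps_n,\eta_n$, starting with $H_0=\id$ and $\eps_0=1/10$. To these we associate:
\begin{itemize}
\item[--] the coordinates $(p_n,q_n)$ of $H_n$,
\item[--] the closed annuli $A_{n,x}=\{z\in\TT^2:\|p_n(z)-x\|\le\eps_n\}$, for $x\in\TT^1$,
\item[--] the diffeomorphisms $f_n=H_n^{-1}\circ R_\rho\circ H_n$.
\end{itemize}
We also fix a dense sequence $(\varphi_j)_{j\ge0}$ in $C(\TT^2,\RR)$.

\paragraph{2.c -- Inductive properties.}
For all $n\ge0$ we require the following.
\begin{enumerate}
\item\label{P1} One has $\eps_{n+1}\le\eps_n/2$, and $d(H_nz,H_nz')\le3\eps_n$ implies $d(z,z')\le2^{-n}$.
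\item\label{P2} One has $|p_{n+1}-p_n|\le\eps_n/2$ on $\RR^2$.
\item\label{P3} For each $x\in\TT^1$ there is an $\eps_n$-crooked map $g_{n,x}\colon\TT^1\to\TT^1$ such that $\|q_n-g_{n,x}\circ q_{n+1}\|\le\eps_n$ on $A_{n+1,x}$.
\item\label{P4} One has $\eta_{n+1}\le\eta_n/2$ and $d_r(f_{n+1},f_n)\le\eta_n/2$. There is $T_n\ge1$ such that every $g\in\cD^r$ with $d_r(g,f_n)\le\eta_n$ satisfies
$$\sup_{\TT^2}\Big|\frac1{T_n}\sum_{i=0}^{T_n-1}\varphi_j\circ g^i-\int\varphi_j\,d\lambda\Big|\le2^{-n}\qquad\text{for } j\le n.$$
\end{enumerate}
Theorem~\ref{t.A} uses two more properties.
\begin{enumerate}
\setcounter{enumi}{4}
\item\label{P5} There is a positive integer $K_n$ such that $K_n\eps_{n+1}\le\eps_n$, and $\|q_n+K_np_{n+1}\|\le\eps_n$ outside a subset of $\TT^2$ of area at most $\eps_n$.
\item\label{P6} The function $p_{n+1}-p_n\colon\TT^2\to\RR$ has modulus of continuity $2^{-n-1}\mu$.
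\end{enumerate}

\begin{proposition}\label{p.ind}
If $\rho$ admits a horizontal $C^r$-resonant sequence $(k_j,l_j)$, then properties \ref{P1}--\ref{P4} can be achieved, with $\eta_0$ arbitrarily small. If $l_j=1$ for all $j$, then properties \ref{P1}--\ref{P6} can be achieved.
\end{proposition}

This is proved in Section~\ref{s.ind}.

\paragraph{2.d -- Proof of Theorems \ref{t.A} and \ref{t.B}.}
\emph{Resonant sequences.} For each integer $M\ge1$, the set
$$\bigcup_{k\ge M}\{\beta:\|k\alpha+\beta\|<e^{-Mk}\}$$
is open. It is dense because $(-k\alpha)_{k\ge M}$ is dense modulo $1$. The set $B_\alpha$ is the intersection of these sets with $\QQ+\QQ\alpha$ removed, so it is a dense $G_\delta$. For $\beta\in B_\alpha$ there is, by definition, a horizontal $C^\omega$-resonant sequence with $l_j=1$.

For Theorem~\ref{t.B} we use the following theorem of Schmidt \cite{Sc}: \emph{if $(\xi_1,\xi_2)$ is totally irrational, there is a sequence of pairs of positive integers $(x_1,x_2)$ along which $\max(x_1,x_2)^\gamma\|x_1\xi_1+x_2\xi_2\|\to0$.} Given $N\ge1$, apply it to $(\alpha,N\alpha+\beta)$ and put $k=x_1+Nx_2$, $l=x_2$. Then $0<l/k<1/N$ and $k^\gamma\|k\alpha+l\beta\|\to0$. A diagonal choice in $N$ gives a horizontal $C^\gamma$-resonant sequence.

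It remains to deduce the conclusions from the inductive properties.

\medskip\noindent
\emph{The diffeomorphism.} By property~\ref{P4}, the sequence $(f_n)$ converges to some $f\in\cD^r$, and $d_r(f,f_n)\le\eta_n$ for all $n$. Let $\nu$ be an $f$-invariant probability measure. Integrating the inequality of property~\ref{P4} for $g=f$ gives $|\int\varphi_j\,d\nu-\int\varphi_j\,d\lambda|\le2^{-n}$ for all $n\ge j$. Hence $\nu=\lambda$. Thus $f$ is uniquely ergodic, and it is minimal because $\lambda$ has full support.

Write $H_n=\id+\phi_n$. Then $f_n-\id=\rho+\phi_n-\phi_n\circ f_n$ has mean $\rho$, and so has $f-\id$. By unique ergodicity $(f^i-\id)/i$ converges uniformly to $\rho$. This proves (i), using only property~\ref{P4}.

\medskip\noindent
\emph{The semi-conjugacy.} By properties \ref{P1} and \ref{P2}, the sequence $(p_n)$ converges uniformly to a map $p$ homotopic to $\pi_1$, and
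\begin{equation}\label{e.p}
|p-p_n|\le\eps_n .
\end{equation}
The relation $p_n\circ f_n=p_n+\alpha$ passes to the limit. Property~\ref{P6}, when it holds, gives the modulus of continuity $t+\mu(t)$ by summation.

\medskip\noindent
\emph{The fibres.} Let $C_x=p^{-1}(x)$. Properties \ref{P1} and \ref{P2} give $A_{n+1,x}\subset A_{n,x}$, and \eqref{e.p} gives $C_x=\bigcap_nA_{n,x}$. So $C_x$ is a continuum. It lies in the open annulus $(x-\frac13,x+\frac13)\times\TT^1$. There it is the zero set of the real function $p-x$, which is negative near one end and positive near the other. Hence $C_x$ separates the sphere obtained by adding the two ends.

The annulus $A_{n,x}$ is the union of the arcs
$$H_n^{-1}\big([x-\eps_n,x+\eps_n]\times\{y\}\big),\qquad y\in\TT^1 .$$
Each has diameter at most $2^{-n}$ by property~\ref{P1}. Each meets $C_x$, by \eqref{e.p} and the intermediate value theorem. Thus $q_n$ maps $C_x$ onto the circle with fibres of diameter at most $2^{-n}$, and $C_x$ is circle-like. It also follows that $C_x$ is within Hausdorff distance $2^{-n}$ of $H_n^{-1}(\{x\}\times\TT^1)$. So $x\mapsto C_x$ is a uniform limit of continuous maps, and is continuous.

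Now let $z,z'\in C_x$ have images under $g_{n,x}\circ q_{n+1}$ within $\eps_n$. Then $\|q_n(z)-q_n(z')\|\le3\eps_n$ by property~\ref{P3}, and $\|p_n(z)-p_n(z')\|\le2\eps_n$ by \eqref{e.p}. Property~\ref{P1} gives $d(z,z')\le2^{-n}$. By Lemma~\ref{l.HI}, $C_x$ is hereditarily indecomposable. By Fearnley's theorem it is a pseudo-circle, and (ii) is proved.

\medskip\noindent
\emph{The isomorphism.} Assume property~\ref{P5}, and define $\sigma_n\colon\TT^1\to\TT^2$ by
$$\sigma_n(x)=H_n^{-1}(x,-K_nx).$$
For $z$ outside a set of area at most $\eps_n$, property~\ref{P5} and \eqref{e.p} give
$$\|p_n(z)-p(z)\|\le\eps_n,\qquad \|q_n(z)+K_np(z)\|\le\eps_n+K_n\eps_{n+1}\le2\eps_n .$$
So $d(z,\sigma_n(p(z)))\le2^{-n}$ by property~\ref{P1}. Since $\sum\eps_n<\infty$, the Borel--Cantelli lemma shows that $\sigma_n(p(z))\to z$ for $\lambda$-almost every $z$.

The measure $p_*\lambda$ is $R_\alpha$-invariant, so it is the Lebesgue measure. Hence $\sigma=\lim\sigma_n$ is a Borel map defined almost everywhere on $\TT^1$, and $\sigma\circ p=\id$ almost everywhere. This proves (iii). \qed

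\section{Inductive construction}\label{s.ind}

We now prove Proposition~\ref{p.ind}. At each step we choose first a profile $\theta$, then a term $(k,l)$ of the resonant sequence, and finally $\eps_{n+1}$ and $\eta_{n+1}$.

\paragraph{3.a -- The profile.}
The first lemma is classical \cite{Bi}. We recall its proof.

\begin{lemma}\label{l.kappa}
For every $\eta>0$ there is a continuous $\eta$-crooked surjection $\Theta\colon\TT^1\to[0,1]$ which vanishes outside an arc of length $\eta$.
\end{lemma}

\begin{proof}
We build a $1$-crooked path $\kappa_N$ in $[0,N]$ from $0$ to $N$. For $N=0,1$ an affine path works. For $N\ge2$, follow $\kappa_{N-1}$ until a time $t_1$, then $1+\kappa_{N-2}$ backwards until a time $t_2>t_1$, and then $1+\kappa_{N-1}$.

Let $a<b$; we may assume $\kappa_N(a)\ne\kappa_N(b)$. Shrinking $[a,b]$ without changing the two end values, we may also assume that the values on $(a,b)$ lie strictly between them. If $(a,b)$ contains neither $t_1$ nor $t_2$, the induction hypothesis applies. If it contains $t_1$, then an end value exceeds $N-1$, so $b>t_2$ and $\kappa_N(b)>N-1$. If it contains $t_2$, then likewise $a<t_1$ and $\kappa_N(a)<1$. In either case it contains both, and we take $s=t_1$, $t=t_2$.

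Parametrize $\kappa_N$ by $[0,1]$, with $N\ge1/\eta$. Take $\Theta=\frac1N\kappa_N\circ\tau$, where $\tau\colon\TT^1\to[0,1]$ is a continuous surjection vanishing outside an arc of length $\eta$.
\end{proof}

\begin{lemma}\label{l.theta}
For every $\eps\in(0,1)$ there is a real $1$-periodic trigonometric polynomial $\theta$ such that:
\begin{itemize}
\item[(a)] for every $c\in[0,1]$, the map $\RR\to\TT^1$, $u\mapsto cu+\theta(u)\bmod1$, is $\eps$-crooked;
\item[(b)] $\|u+\theta(u)\|\le\eps$ for $u\in\TT^1$ outside a set of measure at most $\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\eta=\eps/4$ and let $\Theta$ be given by Lemma~\ref{l.kappa}. Choose a continuous $1$-periodic function $\theta_0$ with $\theta_0(u)=-u$ on $[0,1-\eta]$. Take an integer $N$ so large that, for every $c\in[0,1]$, the function $L_c(u)=cu+\theta_0(u)$ varies by at most $\eta$ on every interval of length $2/N$. Put $G_c(u)=L_c(u)+\Theta(Nu)$.

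We claim that $G_c$ is $2\eta$-crooked modulo $1$. Let $a\le b$. If $b-a\le2/N$, the points $s,t$ given by the crookedness of $u\mapsto\Theta(Nu)$ work. Suppose that $b-a>2/N$. On $[a,a+1/N]$ the function $\Theta(Nu)$ takes all values in $[0,1]$. So this interval contains a point $s$ with $L_c(a)+\Theta(Ns)\equiv G_c(b)$ modulo $1$, and then $\|G_c(s)-G_c(b)\|\le\eta$. In the same way $[b-1/N,b]$ contains a point $t$ with $\|G_c(t)-G_c(a)\|\le\eta$. Since $s\le t$, the claim follows.

Moreover $G_1$ vanishes on $[0,1]$ outside a set of measure at most $2\eta$. Hence any real trigonometric polynomial uniformly within $\eta$ of $u\mapsto\theta_0(u)+\Theta(Nu)$ satisfies (a) and (b).
\end{proof}

\paragraph{3.b -- Construction of $H_{n+1}$.}
Consider a real trigonometric polynomial $\theta$, a vector $w\in\ZZ^2\setminus\{0\}$ and a vector $v\in\RR^2$ with $w\cdot v=0$ and $|v|=1$. The \emph{shear}
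\begin{equation}\label{e.shear}
h(z)=z-\theta(w\cdot z)\,v
\end{equation}
preserves the function $w\cdot z$ and has Jacobian $1$. Its inverse is $z\mapsto z+\theta(w\cdot z)v$. So $h\in\cD^\omega$.

\begin{lemma}\label{l.comm}
If $\theta$ is fixed and $w$ runs through a $C^r$-resonant sequence, then $h^{-1}\circ R_\rho\circ h\to R_\rho$ in $\cD^r$.
\end{lemma}

\begin{proof}
One computes
$$h^{-1}\circ R_\rho^{\pm1}\circ h(z)=z\pm\rho+\psi_\pm(w\cdot z)\,v,\qquad \psi_\pm(u)=\theta(u\pm w\cdot\rho)-\theta(u).$$
The trigonometric polynomials $\psi_\pm$ have degree at most $D=\deg\theta$, and their coefficients are $O(\|w\cdot\rho\|)$. For $|j|\le D$ and any real $M\ge1$, the function $e^{2\pi ij\,w\cdot z}$ has $C^M$ norm $O(|w|^M)$. It is also bounded by $e^{4\pi DM|w|}$ on $\{z\in\CC^2:|z|\le M\}$. The lemma follows from the definition of resonance.
\end{proof}

Suppose that $H_n,\eps_n,\eta_n$ have been constructed. Let $\theta$ be given by Lemma~\ref{l.theta} with $\eps=\eps_n$. It is fixed from now on. For a term $w=(k,l)$ of the horizontal resonant sequence with $l\le k$, take $v=(-l/k,1)$, define $h_{n+1}$ by \eqref{e.shear}, and set $H_{n+1}=h_{n+1}\circ H_n$. Then
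\begin{equation}\label{e.rec}
\begin{gathered}
p_{n+1}=p_n+\tfrac lk\,\theta(u),\qquad q_n=q_{n+1}+\theta(u),\\
\text{where }\ u=kp_n+lq_n=kp_{n+1}+lq_{n+1}.
\end{gathered}
\end{equation}

\paragraph{3.c -- Choice of $(k,l)$.}
We take $(k,l)$ far enough in the sequence for the following to hold.

Since $l/k\to0$, formula \eqref{e.rec} gives property~\ref{P2}. Since
$$f_{n+1}=H_n^{-1}\circ\big(h_{n+1}^{-1}\circ R_\rho\circ h_{n+1}\big)\circ H_n$$
and $H_n$ is fixed, Lemma~\ref{l.comm} gives $d_r(f_{n+1},f_n)\le\eta_n/2$.

Suppose that $l=1$ along the sequence. Then $p_{n+1}-p_n=\frac1k\theta(kp_n+q_n)$ is bounded by $C/k$ and is $C$-Lipschitz, for some $C$ independent of $k$. Its values at two points at distance $t$ thus differ by at most $\min(Ct,2C/k)$. Choose $t_0>0$ such that $Ct\le2^{-n-1}\mu(t)$ for $t\le t_0$. Property~\ref{P6} holds as soon as $2C/k\le2^{-n-1}\mu(t_0)$.

\paragraph{3.d -- Choice of $\eps_{n+1}$ and $\eta_{n+1}$.}
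The map $H_{n+1}$ is now fixed. By uniform continuity of its inverse, we can choose $\eps_{n+1}\le\eps_n/2$ such that the implication in property~\ref{P1} holds at rank $n+1$, and such that
\begin{equation}\label{e.eps}
k\,\eps_{n+1}\,(1+\sup|\theta'|)\le\eps_n .
\end{equation}

For $x\in\TT^1$, let $g_{n,x}(y)=y+\theta(kx+ly)$. Choosing a real representative of $x$, we have $g_{n,x}(y)=G(kx+ly)-kx/l$, where $G(u)=u/l+\theta(u)$. So $g_{n,x}$ is $\eps_n$-crooked, by Lemma~\ref{l.theta}(a) with $c=1/l$. On $A_{n+1,x}$, formulas \eqref{e.rec} and \eqref{e.eps} give
$$\|q_n-g_{n,x}\circ q_{n+1}\|\le\big|\theta(kp_{n+1}+lq_{n+1})-\theta(kx+lq_{n+1})\big|\le\eps_n .$$
This is property~\ref{P3}.

If $l=1$, then \eqref{e.rec} gives $q_n+kp_{n+1}=u+\theta(u)$. Since $H_{n+1}$ preserves area, the map $u\colon\TT^2\to\TT^1$ sends $\lambda$ to the Lebesgue measure. So Lemma~\ref{l.theta}(b) and \eqref{e.eps} give property~\ref{P5} with $K_n=k$.

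Finally, $f_{n+1}$ is conjugate to $R_\rho$ by an area-preserving map, so it is uniquely ergodic with invariant measure $\lambda$. For some $T_{n+1}$, the map $g=f_{n+1}$ therefore satisfies the inequalities of property~\ref{P4} at rank $n+1$ strictly. They persist on a closed ball around $f_{n+1}$ of some radius $\eta_{n+1}\le\eta_n/2$. The numbers $T_0$ and $\eta_0$ are chosen in the same way, with $\eta_0$ as small as we wish. This proves Proposition~\ref{p.ind}. \qed

\section{Pseudo-arcs, uniqueness of the semi-conjugacy and further remarks}\label{s.remarks}

To obtain pseudo-arcs we alternate almost vertical and almost horizontal shears of small amplitude. Stretching alternately in two directions is also the principle of \cite{LW}.

\begin{proof}[Proof of Theorem~\ref{t.C}]
It suffices to construct $f\in\cD^r$ when $\rho$ has both a horizontal and a vertical $C^r$-resonant sequence. Indeed, for $r=\gamma$ this always holds, by the argument of 2.d and its symmetric version. For $r=\omega$ and a given irrational $\alpha$, it holds when $\beta$ belongs to $B_\alpha$ and to all the dense open sets $\bigcup_{l\ge M}\{\beta:\|\alpha+l\beta\|<e^{-Ml}\}$.

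We work in $\RR^2$. Start with $H_0=\id$, $a_1=1/100$ and $\eta_0$ as in 3.d. Given $H_{n-1}$ and $a_n$, choose successively:
\begin{itemize}
\item[--] a number $a_{n+1}\in(0,a_n/100]$ such that $|H_{n-1}z-H_{n-1}z'|\le5a_{n+1}$ implies $|z-z'|\le2^{-n}$;
\item[--] an $a_{n+1}$-crooked trigonometric polynomial $\theta_n$ with image $[0,a_n]$, obtained by approximating a function from Lemma~\ref{l.kappa} and rescaling it affinely;
\item[--] a term $w_n=(k,l)$ of the horizontal sequence if $n$ is odd, and of the vertical sequence if $n$ is even, with $\min(k/l,l/k)\le1/10$ and $|w_n|a_{n+1}\ge2$.
\end{itemize}
Let $v_n=(-l/k,1)$ for odd $n$ and $v_n=(1,-k/l)$ for even $n$. Let $h_n$ be the shear \eqref{e.shear} defined by $\theta_n,w_n,v_n$, and let $H_n=h_n\circ H_{n-1}$. Taking $w_n$ far enough in its sequence and choosing $\eta_n$ as in 3.d, we obtain property~\ref{P4} by Lemma~\ref{l.comm}. So the maps $f_n$ converge to some $f\in\cD^r$ satisfying (i).

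We have $H_{n-1}=H_n+t_nv_n$, where $t_n=\theta_n(w_n\cdot H_n)$ takes values in $[0,a_n]$. Hence $(H_n)$ converges uniformly to a map $P$ with $|P-H_n|\le2a_{n+1}$ and $P\circ f=R_\rho\circ P$. Fix $\zeta\in\RR^2$. The closed topological discs
$$D_n=\{z:|H_n(z)-\zeta|\le2a_{n+1}\}$$
decrease, and their intersection is $X=P^{-1}(\zeta)$. So $X$ is a continuum. It lies in the small square $D_0$, so it projects homeomorphically onto the corresponding fibre in $\TT^2$. On $D_n$ we have
\begin{equation}\label{e.seg}
|H_{n-1}-\zeta-t_nv_n|\le2a_{n+1}.
\end{equation}

We claim that $t_n(D_m)=[0,a_n]$ whenever $1\le n\le m$. As $D_m$ is connected, it is enough to show that $w_n\cdot H_n$ varies by at least $1$ on $D_m$. We use descending induction on $n$. For $n=m$ this is clear, since $H_m(D_m)$ is a square of side $4a_{m+1}$. Let $n<m$. By the claim and \eqref{e.seg} at rank $n+1$, the set $H_n(D_m)$ contains points within $2a_{n+2}$ of $\zeta$ and of $\zeta+a_{n+1}v_{n+1}$. Since $|w_n\cdot v_{n+1}|\ge0.99\,|w_n|$, the variation is at least
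$$|w_n|\,(0.99\,a_{n+1}-8a_{n+2})\ge1 .$$
This proves the claim. By compactness $t_n(X)=[0,a_n]$; in particular $X$ is not a point.

If $z,z'\in X$ and $|t_n(z)-t_n(z')|\le a_{n+1}$, then \eqref{e.seg} and the choice of $a_{n+1}$ give $|z-z'|\le2^{-n}$. So $X$ is arc-like. It is hereditarily indecomposable by Lemma~\ref{l.HI}, applied with $\xi=w_n\cdot H_n\bmod 1$ and $g=\theta_n$. By Bing's theorem it is a pseudo-arc. Finally, \eqref{e.seg} shows that $X$ is within Hausdorff distance $2^{-n}$ of the arc $H_{n-1}^{-1}(\zeta+[0,a_n]v_n)$, which depends continuously on $\zeta$. So the fibres vary continuously.
\end{proof}

We return to Theorem~\ref{t.A}. For the example of \cite{BCJ}, uniqueness of the semi-conjugacy is proved there within a homotopy class, and unboundedness of the deviations is sketched. For our examples both follow from (iii).

\begin{proposition}
Let $f$ and $p$ be as in Theorem~\ref{t.A}.
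\begin{itemize}
\item[(a)] Every continuous semi-conjugacy from $f$ to a circle rotation has the form $jp+c$ with $j\in\ZZ$ and $c\in\TT^1$.
\item[(b)] The deviations $(f^n(z)-z-n\rho)\cdot v$ of the lift are bounded in $(n,z)$ if and only if $v\in\RR\times\{0\}$.
\item[(c)] If $p(z)=p(z')$, then $\frac1N\sum_{i<N}d(f^iz,f^iz')\to0$, uniformly in such pairs.
\end{itemize}
\end{proposition}

\begin{proof}
(a) If $p'$ is such a semi-conjugacy, then $e^{2\pi ip'}$ is an eigenfunction of $f$. By (iii) it equals a constant multiple of some $e^{2\pi ijp}$ almost everywhere, hence everywhere by continuity.

(b) The horizontal deviations are bounded because $p-\pi_1$ is bounded. If the deviations were bounded in another direction, the vertical ones would be bounded too. The Gottschalk--Hedlund theorem would then give a continuous function $\phi$ on $\TT^2$ with $\pi_2\circ f-\pi_2-\beta=\phi-\phi\circ f$. So $\pi_2+\phi$ would be a semi-conjugacy to $R_\beta$ homotopic to $\pi_2$, contradicting (a).

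(c) Any $(f\times f)$-invariant probability measure on the compact set $\{p(z)=p(z')\}$ has both marginals equal to $\lambda$. By (iii) it is carried by the diagonal. Apply this to the limits of empirical measures.
\end{proof}

In the terminology of \cite{DG}, $f$ is a minimal isomorphic extension of $R_\alpha$, hence is mean equicontinuous, although no fibre is a point. Note also that if $R_{(\alpha,\alpha')}$ is any minimal translation of $\TT^m=\TT^1\times\TT^{m-1}$, then $f\times R_{\alpha'}$ is a non-standard real-analytic realization of it on $\TT^{m+1}$.

\medskip
We end with the limits of these results. A map $p$ satisfying (ii) is never Lipschitz. Otherwise almost every fibre would have finite length, by the coarea formula. But a continuum of finite length is arcwise connected \cite[Chapter 3]{Fa}, and the pseudo-circle contains no arc.

All our examples can be taken arbitrarily close to $R_\rho$ in $\cD^r$. In this local form, Theorem~\ref{t.B} is false for $C^\infty$ maps. Indeed, if the vector $\rho$ is Diophantine, then every diffeomorphism with rotation set $\{\rho\}$ which is sufficiently $C^\infty$-close to $R_\rho$ is smoothly conjugate to it \cite{Ka}, and the fibres of $p$ are then circles. There is no conflict with Theorem~\ref{t.A}, where the vector $\rho$ is Liouville even when $\alpha$ is Diophantine. This is in the spirit of a suggestion of Benhenda \cite{Be}, who proposed to look for Diophantine eigenvalues among Liouville pseudo-rotations of the annulus. We do not know the best regularity in Theorem~\ref{t.B}. The exponent $\gamma$ is optimal in Schmidt's theorem \cite{Ro}, so going further would require another argument.

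\end{document}
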